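\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\M{\mathbb M}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand\Id{{\rm Id}}
\newcommand\er{\mathfrak e}
\newcommand\dd{\mathfrak d}
\newcommand\HH{\mathcal H}
\newcommand\KK{\mathcal K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\newcommand\step[1]{\smallskip\noindent\emph{Step #1}}

\title[Nonlocal sharp-interface limits for multiwell energies]{Stress-free needles and nonlocal sharp-interface limits for multiwell solid-solid phase transitions}
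\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the sharp-interface limit of a singularly perturbed multiwell elastic energy need not be a surface energy. In every dimension $d\ge10$ we construct a frame-indifferent density with finitely many wells and quadratic growth, together with a polyhedral stress-free deformation whose limiting energy exceeds the sum of the energies of its flat interfaces by an arbitrarily large factor. Without frame-indifference, this already happens in dimension three. The cheap transition layers emit stress-free needles which coalesce on all scales, and which cannot be disposed of inside an enclosed phase. The proof combines a monotone charge of fractional homogeneity with a multiwell rigidity estimate for shears.
\end{abstract}
\maketitle

\section{Introduction}

A crystal undergoing a martensitic transformation usually has more than two stress-free phases: there are three variants in a cubic-to-tetragonal transformation, and twelve in a cubic-to-monoclinic one. In nonlinear elasticity they are encoded by a frame-indifferent density $W$ vanishing on
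\[
K=SO(d)A_1\cup\dots\cup SO(d)A_N .
\]
Rank-one connections between the wells allow for arbitrarily fine mixtures \cite{BJ}. A length scale is restored by the diffuse-interface energy
\begin{equation}\label{eq:I}
I_\eps(y):=\frac1{\eps^2}\int_\Omega W(\nabla y)\,dX+\eps^2\int_\Omega|\nabla^2y|^2\,dX,\qquad y\in H^2(\Omega;\R^d).
\end{equation}
As $\eps\to0$, the energy is expected to concentrate on the phase boundaries, with a $\Gamma$-limit of the form
\begin{equation}\label{eq:surf}
\int_{J_{\nabla y}}\varphi(X,\nabla y^+,\nabla y^-,\nu)\,d\mathcal H^{d-1},\qquad \varphi\ge0 .
\end{equation}

For liquid-liquid transitions, where the phase variable need not be a gradient, such a representation holds for any finite number of wells \cite{MM,Baldo}. For solids it was established by {\sc S.~Conti}, {\sc I.~Fonseca}, and {\sc G.~Leoni} \cite{CFL} without frame-indifference and under structural assumptions on $W$, and by {\sc S.~Conti} and {\sc B.~Schweizer} \cite{CS,CS2} in the frame-indifferent planar case. {\sc E.~Davoli} and {\sc M.~Friedrich} \cite{DF} reached arbitrary dimension by adding an anisotropic penalization; see \cite{DF2,DDFS} for later developments. These works treat two wells, for which limiting deformations are laminates.

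With more wells, interfaces meet along edges and may enclose a phase. {\sc A.~Poliakovsky} \cite{P1,P2} bounded the limit from below and from above by two functionals of type \eqref{eq:surf}. The lower density is the optimal-profile energy of a flat interface, and the upper one is computed with periodic profiles. He conjectured that the lower bound is sharp, and asked whether the two densities agree. The difficulty, as in \cite{CS,DF}, is to glue optimal transition layers together.

We prove that for multiwell energies this gluing is in general impossible. Let $I'$ and $I''$ be the lower and upper $\Gamma$-limits of $I_\eps$ in $L^1$. The assumptions H1.--H4.\ are the usual ones and are listed in Section \ref{sec:model}.

\begin{theorem}[Nonlocality of the sharp-interface limit]\label{thm:main}
Let $d\ge10$, let $\Omega\subset\R^d$ be a cube, and let $M>1$. There exist a density $W$ satisfying {\rm H1.--H4.}, with finitely many wells of equal determinant, and a piecewise affine deformation $y_0$ with $\nabla y_0\in K$, with the following property. The set $J_{\nabla y_0}$ consists of $18$ flat facets. If $y_i$ is the deformation with a single flat interface which agrees with $y_0$ near the relative interior of the $i$-th facet, then
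\begin{equation}\label{eq:main}
M\sum_{i=1}^{18}I''(y_i)<I'(y_0)\le I''(y_0)<+\infty .
\end{equation}
In particular, no subsequence of $I_\eps$ has a $\Gamma$-limit of the form \eqref{eq:surf}.
\end{theorem}

The last assertion holds because any functional \eqref{eq:surf} takes at $y_0$ a value not larger than the sum of its values at the $y_i$. The mechanism is three-dimensional, and the other dimensions only provide enough components. In the framework of \cite{CFL} we thus obtain the following.

\begin{corollary}[Dimension three, without frame-indifference]\label{cor:3d}
The conclusions \eqref{eq:main} and the failure of \eqref{eq:surf} also hold for maps from a cube in $\R^3$ into $\R^7$, with a continuous density comparable to the squared distance from a finite subset of $\M^{7\times3}$.
\end{corollary}

The wells are constructed for the purpose and are numerous. We do not decide the frame-indifferent problem for $3\le d\le9$, and we do not identify the nonlocal limit.

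We now describe the mechanism, taking the width of the transition layers as unit of length. A \emph{needle} is a stress-free tube of minority phases. If its diameter is $t$, it costs $t$ per unit length, and it can be tapered off elastically at cost $t^{5/2}$. We assign to it a \emph{charge} of order $t^{2+\gamma}$, with $\gamma>0$ small, which no stress-free deformation can decrease. The density $W$ is such that an interface is cheap only if it emits a positive charge per unit area. A flat interface disposes of this charge through a tree of needles, with diameters $t_j$ and spacings $\ell_j$ satisfying $t_j\ll\ell_j\ll t_j^{1+\gamma/2}$. The tree has small energy $\sum_jt_j/\ell_j$, is invisible in the limit, and leaves the body through $\partial\Omega$. If the phase containing the needles is enclosed, the charge cannot escape, and the interfaces become expensive.

Self-similar branching goes back to \cite{KM}, and trees of flux tubes are familiar from superconductors \cite{CGOS}. Stress-free inclusions for four wells were pointed out in \cite{JL}. The new ingredient here is the charge, a null Lagrangian with a weight of fractional homogeneity. To use it in the presence of rotations we prove a rigidity estimate, Theorem \ref{thm:rig}. As in \cite{DF}, it keeps track of the phases and exploits an anisotropy. Our anisotropy, however, is independent of $\eps$ and is removed by a linear change of variables, so that Theorem \ref{thm:main} concerns the unmodified energy \eqref{eq:I}.

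Section \ref{sec:model} fixes the setting, and Section \ref{sec:rig} contains the rigidity estimate. The needles are constructed in Section \ref{sec:needles}. In Section \ref{sec:transitions} we prove the lower bound and the main results.

\subsection*{Notation}
We write $d=3+m$ with $m\ge7$, and $X=(x,z)\in\R^3\times\R^m$, $x=(x',x_3)$, $y=(y^x,y^z)$. We set $Q_r(Y)=Y+(-r,r)^d$ and, for a parameter $\sigma\in(0,1)$,
\[
B_r(Y)=Y+(-r,r)^3\times(-\sigma r,\sigma r)^m .
\]
The center is omitted when $Y=0$. Piecewise affine maps are continuous and have locally finitely many polyhedral pieces. The symbols $c_d,C_d$ denote dimensional constants.

\section{The model}\label{sec:model}

We consider densities $W:\M^{d\times d}\to[0,+\infty)$ with the following properties:
\begin{itemize}
\item[H1.] (Regularity) $W$ is continuous;
\item[H2.] (Frame-indifference) $W(RF)=W(F)$ for all $R\in SO(d)$;
\item[H3.] (Wells) $\{W=0\}=K=\bigcup_{j=1}^NSO(d)A_j$, with $\det A_j>0$;
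\item[H4.] (Quadratic growth) $c_1\dist^2(\cdot,K)\le W\le c_2\dist^2(\cdot,K)$ for some $c_1,c_2>0$.
\end{itemize}
Our wells are built from the \emph{shears}
\[
S(P):=\begin{pmatrix}\Id&0\\P&\Id\end{pmatrix},\qquad P\in\M^{m\times3}.
\]
If $F\in SO(d)S(P)$, then $F$ is isometric on $\{0\}\times\R^m$, the first three rows of $F^{-1}$ are orthonormal, and $P$ is the lower left block of $F^TF$.

For $\lambda\ge1$ we introduce
\begin{equation}\label{eq:El}
E_\lambda(y,U):=\int_U\Big(W(\nabla y)+|\nabla_x^2y|^2+2\lambda^2|\nabla_x\nabla_zy|^2+\lambda^4|\nabla_z^2y|^2\Big)\,dX .
\end{equation}
This is \eqref{eq:I} in other coordinates. Indeed, let $\Delta_\lambda(x,z)=(x,\lambda z)$ and $L=\eps^{-2}$. The functional $I_\eps$ with density $W(\,\cdot\,\Delta_\lambda^{-1})$ satisfies
\begin{equation}\label{eq:change}
I_\eps\big(L^{-1}y(L\Delta_\lambda\,\cdot\,)\big)=\lambda^{-m}L^{1-d}E_\lambda(y,L\Delta_\lambda\Omega),
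\end{equation}
and H1.--H4.\ are preserved by this substitution.

We use two results of \cite{FJM}. On a bounded Lipschitz domain in $\R^n$, $n\ge2$, every $y\in H^1$ satisfies
\begin{equation}\label{eq:FJM}
\min_{R\in SO(n)}\|\nabla y-R\|_{L^2}\le C\|\dist(\nabla y,SO(n))\|_{L^2}.
\end{equation}
Moreover, for every $t>0$ there is a map $\bar y$ with
\begin{equation}\label{eq:trunc}
|\nabla\bar y|\le Ct,\qquad \int|\nabla y-\nabla\bar y|^2\le C\int_{\{|\nabla y|>t\}}|\nabla y|^2 .
\end{equation}
Both constants are invariant under dilations of the domain.

\section{Multiwell rigidity}\label{sec:rig}

In this section we show that, if the phase boundaries are almost parallel to the $z$-directions, then all sheared phases have the same rotation.

\begin{theorem}[Rigidity of shears]\label{thm:rig}
There is $b=b(d)\in(0,1]$ with the following property. For each $M_0\ge1$ there are $\sigma,\delta_0,\eta\in(0,1)$, and for each $N$ there is $C>0$, such that the following holds. Let $\chi_1,\dots,\chi_N$ be the characteristic functions of a partition $(E_j)_j$ of $B_{100}$ with
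\[
\sum\nolimits_j|D\chi_j|(B_{100})\le M_0\sigma^m,\qquad\sum\nolimits_j|D_z\chi_j|(B_{100})\le\eta,
\]
and let $P=\sum_jP_j\chi_j$ with $|P_j|\le\delta_0$. Then for every $y\in H^1(B_{100};\R^d)$ there is $R\in SO(d)$ such that
\[
\int_{B_1}|\nabla y-RS(P)|^2\le C(\delta+\delta^b),\qquad\text{where }\ \delta:=\int_{B_{100}}\dist^2(\nabla y,SO(d)S(P)).
\]
\end{theorem}

\begin{remark}[Comparison with earlier estimates]
The multiwell estimates in \cite{CS,CC,JL} require a predominant phase. Here there is none, and stress-free inclusions are allowed. The exponent is not sharp, but it does not depend on the wells, which is what we need. Step II below is the argument on pairs of points from \cite{CS,JL}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:rig}]
By \eqref{eq:FJM} we may assume that $\delta$ is small. We write $\delta^*$ for any quantity bounded by $C\delta^c$ with $c=c(d)>0$, and set $\dd=\dist(\nabla y,SO(d)S(P))$. We fix $\sigma=\vartheta/M_0$, where $\vartheta=\vartheta(d)$ is small, and then take $\delta_0$ and $\eta$ small in terms of $\sigma$. If $\iota$ is an affine isometric embedding and $\xi=\sum_lt_l\xi_l$ is a convex combination, then for every $Y$
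\begin{equation}\label{eq:conv}
|Y-\iota(\xi)|^2=\sum\nolimits_lt_l\big(|Y-\iota(\xi_l)|^2-|\xi-\xi_l|^2\big).
\end{equation}

\step{I: Regularization.} Let $q$ be a cube of side $s$, and let $E_j$ be the largest phase in $q$. The relative isoperimetric inequality gives $|q\setminus E_j|\le Cs\sum_i|D\chi_i|(q)$. Applying \eqref{eq:FJM} to $y\circ S(P_j)^{-1}$ and summing over overlapping cubes, we get for small $s$
\begin{equation}\label{eq:transl}
\int_{B_{99}}|\nabla y(\cdot+h)-\nabla y|^2\le C(\delta+s)\qquad\text{for }|h|\le s.
\end{equation}
We mollify $y$ at scale $s=\delta^{1/(2d)}$. This changes $\nabla y$ by $\delta^*$ in $L^2$, and \eqref{eq:transl} persists on a smaller box. By \eqref{eq:FJM} on balls of radius $s$, the new gradient is everywhere within $C_d\delta_0+C\delta^{1/4}$ of $SO(d)$. We may thus assume that, on $B_{98}$, $y$ is smooth, $\dist(\nabla y,SO(d))\le C_d\delta_0$, and $\int\dd\le\delta^*$.

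By \eqref{eq:FJM} and the Lipschitz bound, $y$ is uniformly close to a rigid motion on $B_{98}$ and on each ball, with a relative error tending to zero with $\delta_0$. After a rigid motion we therefore have $|y-{\rm id}|\le\sigma^3$, the map $y$ is $2$-bi-Lipschitz on $B_{95}$, and $y(B_{95})\supset B_{90}$. Let $f$ be the $x$-component of $y^{-1}$. The operator norms of $\nabla_zy$ and $(\nabla f)\circ y$ are at most $1+C\dd$. Averaging along parallel segments in a thin tube, we obtain for all points of $B_{80}$
\begin{equation}\label{eq:short}
|y(x,z)-y(x,\bar z)|\le|z-\bar z|+\delta^*,\qquad|x-\bar x|\le|y(x,z)-y(\bar x,\bar z)|+\delta^* .
\end{equation}

\step{II: Four flat fibers.} Let $a_1,\dots,a_4\in\R^3$ be the vertices of a regular tetrahedron centered at $0$ with inradius $10$. There are $c_d\sigma^{-3}$ disjoint cubes $Q_{60\sigma}(x,0)$ with $|x-a_i|\le1$. One of them, $q_i$, satisfies
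\[
\sum\nolimits_j|D\chi_j|(q_i)\le C_dM_0\sigma^{m+3}=C_d\vartheta\sigma^{d-1}.
\]
Hence one phase $E_j$ fills all but a fraction $C_d\vartheta$ of $q_i$. Let $q_i'$ be the concentric cube of half the size. By slicing, applied to $E_j$ and to $y(E_j)$, for all but a fraction $C_d\vartheta$ of the pairs $X,\bar X\in q_i'$ the curves $[X,\bar X]$ and $y^{-1}([y(X),y(\bar X)])$ lie a.e.\ in $E_j$, and the integrals of $\dd$ along them are at most $\delta^*$. Integrating $\nabla y$ along the first curve, and $S(P_j)\nabla y^{-1}$ along the image of the second, we find for these pairs
\[
|y(X)-y(\bar X)|=|S(P_j)(X-\bar X)|+O(\delta^*).
\]
Choose $d+1$ points near the vertices of a regular simplex in $q_i'$ which form such pairs with each other and with all but a fraction $C_d\vartheta$ of $q_i'$. Distances from their images determine a point in a Lipschitz way. Thus, off that fraction, $y$ agrees up to $\delta^*$ with the composition of $S(P_j)$ and an isometry.

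For all but a fraction $C_d\sqrt\vartheta$ of the points $x_i$ in the $x$-projection of $q_i'$, this agreement holds on a set of $z$ whose convex hull contains $Z:=(-20\sigma,20\sigma)^m$. By \eqref{eq:conv} and \eqref{eq:short} we then have
\begin{equation}\label{eq:flat}
y(x_i,z)=\iota_i(z)+O(\delta^*)\qquad\text{for all }z\in Z,
\end{equation}
with an affine isometric embedding $\iota_i:\R^m\to\R^d$.

\step{III: The fibers are parallel.} Let $\tilde P$ be a mollification of $P$ at scale $\delta$. By Fubini's theorem we can choose $x_1,\dots,x_4$ as in \eqref{eq:flat} such that, for $i\ne l$,
\[
\int_{[x_i,x_l]\times Z}|\nabla_z\tilde P|\le C(\sigma)\eta,\qquad\int_{[x_i,x_l]\times Z}\big(\dd+|P-\tilde P|\big)\le\delta^* .
\]
Set $h=x_l-x_i$ and solve $\dot z=-\tilde P(x_i+th,z)h$ for $t\in[0,1]$, with $z(0)\in\frac12Z$. Since $\delta_0$ is small, the trajectories stay in $\frac34Z$. The Jacobian of the flow is bounded from below as long as the integral of $|\nabla_z\tilde P|$ along the trajectory is at most $1$. Hence this integral reaches $1$ only for a set of initial points of measure at most $C(\sigma)\eta$. For small $\eta$ it follows that $\int_0^1(\dd+|P-\tilde P|)\,dt\le\delta^*$ for at least half of the initial points. As $S(P)(h,\dot z)=(h,(P-\tilde P)h)$, for these points the vector
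\[
V:=\iota_l(z(1))-\iota_i(z(0))
\]
has length at most $|h|+\delta^*$.

By \eqref{eq:short}, we have $|\iota_l(\bar z)-\iota_i(z)|\ge|h|-\delta^*$ on $Z\times Z$. Thus $(z(0),z(1))$ is an interior almost minimizer of the square of this function, and $V$ is orthogonal to both planes up to $\delta^*$. The difference of two such vectors $V$ is a sum of bounded tangent vectors of the two planes, and is therefore $O(\delta^*)$. Since the initial points fill half of $\frac12Z$, their differences contain a uniformly nondegenerate basis of $\R^m$. Consequently, up to $\delta^*$, the four planes are parallel and have mutual distances $|x_i-x_l|$. After a further rigid motion, of size $C_d\sigma^2$, we have $\iota_i^x=x_i+O(\delta^*)$ on $Z$, and $|y-{\rm id}|\le C_d\sigma^2$.

\step{IV: The $x$-component.} Let $X\in B_4$ and $Y=y(X)$. For each $i$ choose $z_i\in Z$ with $\iota_i^z(z_i)=Y^z$. Then \eqref{eq:short} gives $|x-x_i|\le|Y^x-x_i|+\delta^*$. The point $Y^x$ is a convex combination of the $x_i$, so \eqref{eq:conv} yields $|x-Y^x|\le\delta^*$. For a cut-off function $\psi$ supported in $B_3$ and $i\le3$ we deduce
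\[
\int\psi|\nabla f^i-{\rm e}_i|^2\,dY=\int\psi(|\nabla f^i|^2-1)\,dY+2\int\partial_i\psi\,(f^i-Y^i)\,dY\le\delta^* .
\]
If $R(X)S(P)$ is a closest point to $\nabla y(X)$, then $(\nabla f^i)\circ y=R{\rm e}_i+O(\dd)$. Hence $R={\rm diag}(\Id,R')$ with $R'(X)\in SO(m)$, up to $\delta^*$ in $L^2(B_2)$.

\step{V: The $z$-component.} By \eqref{eq:FJM} on the fibers there are $\mathsf R(x)\in SO(m)$ and $c(x)\in\R^m$ such that, up to $\delta^*$ in $L^2(B_2)$,
\[
R'=\mathsf R(x),\qquad y^z=\mathsf R(x)z+c(x),\qquad\nabla_xy^z=\mathsf R(x)P .
\]
Let $h=t{\rm e}_i$ with $i\le3$ and $|t|\le s$. By \eqref{eq:transl},
\[
\big(\mathsf R(x+h)-\mathsf R(x)\big)z+c(x+h)-c(x)=\mathsf R(x)P(x,z)h
\]
up to $Cs^{3/2}+\delta^*$ in $L^2(B_1)$. For fixed $x$, the right-hand side takes at most $N$ values. The $L^2$-distance of an affine map on a cube from such a function controls its gradient. Hence $\|\mathsf R(\cdot+h)-\mathsf R\|_{L^2}\le Cs^{3/2}+\delta^*$. Summing over $C/s$ increments and choosing $s=\sqrt{\delta^*}$, we see that $\mathsf R$ is constant up to $\delta^*$ in $L^2$. This concludes the proof.
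\end{proof}

\section{Stress-free needles}\label{sec:needles}

This section concerns maps $w=(p,q)$ from $\R^3$ into $\R^3\times\R^3$. We denote by $\mathsf J$ the exchange of $p$ and $q$. With $b$ from Theorem \ref{thm:rig} and a large integer $k$, fixed in Proposition \ref{prop:merge}, we set
\[
\beta:=\frac b{4d},\qquad\gamma:=\frac\beta4,\qquad\Lambda:=k^{3+\gamma}.
\]

\subsection{The charge}
For $U=(p,q,\rho)\in\R^3\times\R^3\times(0,\infty)$ let
\[
|U|_1^2=|p|^2+\Lambda^{-2}|q|^2+\rho^2,\qquad|U|_2^2=\Lambda^{-2}|p|^2+|q|^2+\rho^2 .
\]
We define the $2$-form
\[
\omega:=|U|_1^{\gamma-1}\omega_p+|U|_2^{\gamma-1}\omega_q,\qquad\omega_p:=p^1dp^2\wedge dp^3+p^2dp^3\wedge dp^1+p^3dp^1\wedge dp^2,
\]
and $\omega_q$ likewise. The charge of a needle is the integral of $\omega$ over a cross section. For $H=(H_p,H_q)\in\M^{6\times3}$ put
\[
\Phi_1(H):=\min\{2\det H_p,3\det H_p\}-\Lambda^{-1}|H_q\adj H_p|,\qquad\Phi_2(H):=\Phi_1(\mathsf JH),
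\]
\[
\mathcal A:=\big\{H:\ \Phi_1(H)+t\,\Phi_2(H)\ge0\ \text{ for all }t\in[\Lambda^{\gamma-1},\Lambda^{1-\gamma}]\big\}.
\]

\begin{lemma}[Monotonicity of the charge]\label{lem:charge}
The set $\mathcal A$ is a cone, contains all matrices of rank at most two, and is invariant under $\mathsf J$ and under $H\mapsto HT$ for $\det T\ge0$. For every $U$ and every $H\in\mathcal A$, the value of $d\omega(U)$ on the columns of $(H,0)$ is nonnegative. If $H_q=0$ and $\det H_p>0$, it is at least $2|U|_1^{\gamma-1}\det H_p$.
\end{lemma}

\begin{proof}
The first assertions follow from $\Phi_i(HT)=\det T\,\Phi_i(H)$. The value of $d(|U|_1^{\gamma-1}\omega_p)$ on $(H,0)$ is
\[
|U|_1^{\gamma-1}\Big[\Big(3-(1-\gamma)\frac{|p|^2}{|U|_1^2}\Big)\det H_p-\frac{1-\gamma}{\Lambda^2|U|_1^2}\,q\cdot H_q(\adj H_p)\,p\Big]\ge|U|_1^{\gamma-1}\Phi_1(H).
\]
The second term of $\omega$ is treated in the same way, and $\Lambda^{-1}\le|U|_2/|U|_1\le\Lambda$.
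\end{proof}

\subsection{Coalescence of needles}
A \emph{profile} is a compactly supported piecewise affine map $\R^2\to\R^6$. We write $\phi\preceq\phi'$ if there is a compactly supported piecewise affine map on $\R^2\times[0,1]$, with gradient in $\mathcal A$, which equals $\phi$ at the bottom and $\phi'$ at the top. This relation is transitive. It holds whenever $\phi$ and $\phi'$ are homotopic, keeping the point at infinity fixed, within a two-dimensional polyhedron. Indeed, the homotopy can be made piecewise affine by relative simplicial approximation \cite{Z}, and its gradient then has rank at most two.

Let $\mathbb S=\partial[-1,1]^3$, with a fixed triangulation and a vertex $\xi_*$. Fix a piecewise affine map $\pi:[-\frac12,\frac12]^2\to\mathbb S$ of degree one which sends the boundary to $\xi_*$ and is orientation preserving or degenerate on each piece. To obtain it, map an inner polygon homeomorphically onto the complement of the star of $\xi_*$, and the remaining annulus simplicially onto the star. For $h:\mathbb S\to\R^6$ affine on each triangle, define the profile
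\[
[h](x'):=\begin{cases}h(\pi(x'))&\text{if }|x'|_\infty\le\frac12,\\(2-2|x'|_\infty)_+\,h(\xi_*)&\text{otherwise.}\end{cases}
\]
Our basic profile is $\phi:=[\xi\mapsto(\xi,0)]$.

Given two such maps $h,h'$, move the vertices one at a time from their $h$-values to their $h'$-values. This defines a piecewise affine homotopy on $\mathbb S\times[0,1]$, which we call a \emph{move}. Each of its tetrahedra corresponds to a positively oriented triangle $(\xi_0,\xi_1,\xi_2)$ with moving vertex $\xi_0$. In a positively oriented basis, its differential has the columns
\begin{equation}\label{eq:cols}
h'(\xi_0)-h(\xi_0),\qquad h_1-h(\xi_0),\qquad h_2-h(\xi_0),\qquad\text{with }h_l\in\{h(\xi_l),h'(\xi_l)\}.
\end{equation}
If all these matrices lie in $\mathcal A$, then $[h]\preceq[h']$, with support in $[-1,1]^2\times[0,1]$. On the inner square we compose the move with $\pi$. On the annulus we use a piecewise affine function of $(|x'|_\infty,x_3)$ with the required boundary values, whose gradient has rank at most two.

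If one component of $h$ changes from $r\xi$ to $r'\xi$, up to a fixed translation, its determinant in \eqref{eq:cols} is
\begin{equation}\label{eq:det}
(r'-r)\,r_1r_2\det(\xi_0,\xi_1,\xi_2),\qquad r_1,r_2\in\{r,r'\}.
\end{equation}
In particular, the move from $(r\xi,0)$ to $(r'\xi,0)$ has differentials in $\mathcal A$ whenever $0\le r\le r'$.

\begin{proposition}[Coalescence]\label{prop:merge}
For $k$ large,
\[
\sum_{a\in\{0,\dots,k^3-1\}^2}\phi(\,\cdot-3a)\ \preceq\ \frac{k^3}2\,\mathsf J\phi\Big(\frac{2}{k^3}\,\cdot\Big).
\]
\end{proposition}

\begin{proof}
Divide $[-k^3/2,k^3/2]^3$ into $k^6$ cubes of side $k$, and assign one to each of the $k^6$ profiles. Let $q_0$ be the center of the assigned cube, and let $s=k/4$. We perform the four moves
\[
(\xi,0)\to(2\xi,q_0)\to(3\xi,q_0+\xi)\to(4\xi,q_0+s\xi)\to(0,q_0+2s\xi).
\]
We check the matrices \eqref{eq:cols} using \eqref{eq:det}, with constants independent of $k$.
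\begin{itemize}
\item[(1)] The matrix $H_q$ has rank at most one, so $\Phi_2=0$. Moreover, $\Phi_1\ge c-Ck^3/\Lambda>0$.
\item[(2)] We have $\Phi_1\ge c-C/\Lambda$ and $\Phi_2\ge-C/\Lambda$. Thus $\Phi_1+t\Phi_2\ge c-C\Lambda^{-\gamma}>0$ for $t\le\Lambda^{1-\gamma}$.
\item[(3)] We have $\Phi_1\ge c-Ck/\Lambda>0$. With $r_1,r_2\in\{1,s\}$, we have $\det H_q\ge csr_1r_2$ and $|\adj H_q|\le Csr_1r_2$, so $\Phi_2>0$.
\item[(4)] We have $\Phi_1\ge-C$ and $\Phi_2\ge ck^3$. This suffices, since $k^3\Lambda^{\gamma-1}=k^{2\gamma+\gamma^2}\to\infty$.
\end{itemize}
The resulting sum of profiles takes values in the boundaries of the small cubes and in finitely many segments. Triangulate the large cube so that these sets, and the image of the profile on the right-hand side, lie in the $2$-skeleton. The skeleton is simply connected, so by the Hurewicz theorem its second homotopy group is its group of $2$-cycles. The boundaries of the small cubes add up to the boundary of the large one. Hence the two profiles are homotopic within the skeleton, and the claim follows.
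\end{proof}

From now on $k$ is fixed. We denote by $\Psi$ a map realizing Proposition \ref{prop:merge}, supported in $[-R_0,R_0]^2\times[0,1]$.

\begin{proposition}[A tree of needles]\label{prop:tree}
Let $\kappa\in(0,1)$ and $j_0\in\mathbb N$. There is a piecewise affine map $w:\R^3\to\R^6$, vanishing for $x_3\le0$ and with $|w|=o(x_3)$ uniformly as $x_3\to\infty$, such that:
\begin{itemize}
\item[(i)] $\nabla w$ takes values in a finite subset of $\mathcal A$, whose cardinality and diameter are bounded independently of $\kappa$ and $j_0$. Above a height $h(j_0)$, the values lie in a finite subset of $\mathcal A$ independent of $\kappa$ and $j_0$.
\item[(ii)] For $1<x_3<2$ we have $\nabla q=0$ and $\det\nabla p>0$.
\item[(iii)] For $\Theta\ge4$, the mollification $w_\Theta$ at scale $1/\Theta$ satisfies, with $C$ independent of $\kappa$, $j_0$, and $\Theta$,
\[
\limsup_{R\to\infty}R^{-2}\int_{(-R,R)^3}\big(\Theta|\nabla w_\Theta-\nabla w|^2+\Theta^{-1}|\nabla^2w_\Theta|^2\big)\le C(\kappa^2+2^{-j_0}).
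\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $\ell=3R_0$, $\ell_j=\ell k^{3j}$, and $t_j=(k^3/2)^j$, so that $t_j/\ell_j=2^{-j}/\ell$. Set
\[
\phi_j:=\sum_{a\in\ell_j\Z^2}t_j\,\mathsf J^j\phi\Big(\frac{\cdot-a}{t_j}\Big).
\]

\step{I: Sources.} Color the vertices of the triangular lattice $\Z^2$ by their classes modulo $2$. This defines a periodic simplicial map onto the boundary of a tetrahedron. It is a local homeomorphism off the vertices and covers each face twice per period cell. After a linear change of variables and a piecewise affine identification of the target with $\mathbb S$, we obtain a map $\pi':\R^2\to\mathbb S$ with period lattice $2\ell\Z\times\ell\Z$ and degree two, which preserves the orientation on every piece.

For $0\le x_3\le2$ we compose $\pi'$ with the moves $(0,0)\to(\xi/2,0)\to(\xi,0)$. By \eqref{eq:det} this gives (ii). The maps $(\pi',0)$ and $\phi_0$ have the same degree as maps from the period torus to $(\mathbb S\cup[0,\xi_*])\times\{0\}$. By Hopf's theorem they are homotopic in this two-dimensional polyhedron. We use a piecewise affine homotopy for $2\le x_3\le3$.

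\step{II: The $j$-th generation.} Starting from $\phi_j$, consider the profile centered at $a_0+\ell_ja$, where $a_0\in\ell_{j+1}\Z^2$ and $a\in\{0,\dots,k^3-1\}^2$. We translate it with velocity $-a$ over a height $\ell_j-3t_j$, until its center is $a_0+3t_ja$. The supports remain disjoint, and the gradients have rank at most two. We then insert at each $a_0$ a copy of $t_j\mathsf J^j\Psi(\cdot/t_j)$. These copies have disjoint supports, and they lead to $\phi_{j+1}$. The gradients which occur belong to a finite set independent of $j$. In this generation $|w|\le Ct_j$ and $x_3\ge c\ell_j$, which gives the sublinear growth.

\step{III: Amplitude and energy.} We multiply the sources and the generations $j<j_0$ by $\kappa$. Before generation $j_0$ we insert a layer of height $t_{j_0}$, in which every needle performs the rescaled move $(\kappa\xi,0)\to(\xi,0)$. The triangulation of this move does not depend on $\kappa$, and (i) follows.

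In generation $j$, the $1/\Theta$-neighborhood of the jump set of $\nabla w$ has volume at most $Ct_j\ell_j/\Theta$ per period cell, that is, $C2^{-j}/\Theta$ per unit horizontal area. The inserted layer obeys the same bound with $j=j_0$. The integrand in (iii) vanishes outside these neighborhoods and those in the source layer. It is at most $C\kappa^2\Theta$ below the inserted layer, and at most $C\Theta$ elsewhere. Only generations with period at most $CR$ meet $(-R,R)^3$, so summation gives (iii).
\end{proof}

\subsection{The reduced energy}\label{sec:reduced}
Let $\HH$ be the set of all values of $\nabla w$, let $\HH_+$ be the set of values in (ii), and let $\HH_0\ni0$ be the set of values above $h(j_0)$. We enlarge the three sets so that they are invariant under right multiplication by the $24$ rotations of the cube. Then $\HH\subset\mathcal A$, and $\HH_0$ is independent of $\kappa$ and $j_0$. Writing $G=(g,H)\in\M^{7\times3}$, with first row $g$, we define
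\begin{align*}
\KK&:=\big(\{0\}\times\HH_0\big)\cup\big\{(\pm\kappa{\rm e}_i,0):\ i=1,2,3\big\},\\
\mathcal C&:=\big\{(g,H):\ H\in\HH,\text{ and }H\in\HH_+\text{ if }\kappa/4<|g|<\kappa/2\big\}.
\end{align*}
For $\zeta\in(0,1)$ and $\Theta\ge4$ we set
\[
V(G):=\zeta\dist^2(G,\KK)+\Theta\dist^2(G,\mathcal C),\qquad e(G):=V(G)+|\nabla g|^2+\Theta^{-1}|\nabla H|^2 .
\]
Thus $\KK$ is the set of wells. When $\Theta$ is large, $g$ can cross the shell $\kappa/4<|g|<\kappa/2$ cheaply only while charge is produced. We fix $K_0$, independent of all parameters, with $|(g,H)|\le K_0$ for $|g|\le1$ and $H\in\HH$.

The limiting configuration is $u_0=(v_0,0)$, where
\[
v_0(x):=\kappa\,(|x|_\infty-1)_+ .
\]
Its interfaces are the six faces of $[-1,1]^3$ and twelve facets attached to its edges. Let $u_1,\dots,u_{18}$ be the corresponding maps with a single interface, and let $\bar r:=2000$.

\begin{lemma}[Flat interfaces are cheap]\label{lem:upper}
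For each $i$ there are smooth maps $u_i^L:\R^3\to\R^7$ with $|\nabla u_i^L|\le K_0$, such that $u_i^L(L\,\cdot)/L\to u_i$ locally uniformly and
\[
\limsup_{L\to\infty}L^{-2}\int_{(-\bar rL,\bar rL)^3}e(\nabla u_i^L)\le C(\kappa^2+2^{-j_0})+C(j_0)\,\zeta .
\]
The constants do not depend on $\kappa$, $\zeta$, or $\Theta$, and the first one does not depend on $j_0$.
\end{lemma}

\begin{proof}
For the twelve outer facets we mollify $u_i(L^{-1}\cdot)L$ at unit scale. Then $H=0$ and $|g|\ge\kappa/\sqrt2$, so the gradient stays in $\mathcal C$, and the energy per unit area is at most $C\kappa^2$.

For the face $\{x_3=-1\}$, take a smooth function $v(x_3)$ whose derivative increases from $-\kappa$ to $0$ within $(1,2)$, with $|v''|\le C\kappa$. Then $(\nabla v,\nabla w)$ lies in $\mathcal C$ a.e., and it lies in $\KK$ outside the slab $0<x_3<h(j_0)$. By Proposition \ref{prop:tree}, the translate of $(v,w_\Theta)$ by $-L{\rm e}_3$ has the required properties. The other faces are obtained by rotation.
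\end{proof}

\section{Solid-solid phase transitions}\label{sec:transitions}

\subsection{The energy of an enclosed phase}
We first prove the lower bound for fields $G$ which are approximately $x$-gradients. We regard $u_0$ as a function on $\R^d$ independent of $z$, and the gradients in $e(G)$ are taken in all $d$ variables. Given a function $\mu\ge0$ on $Q_{\bar rL}$, extended by zero, we call $Y\in Q_{2L}$ \emph{regular} if $\int_{Q_r(Y)}\mu\le r^{d-1}$ for all $r>0$.

\begin{proposition}[Lower bound]\label{prop:lower}
There is $E_0>0$, independent of $\kappa$, $j_0$, and $\zeta$, and for every choice of these parameters there is $\tau\in(0,\frac12)$, with the following property for $\Theta=\tau^{-2}$. There is no sequence $L\to\infty$ of Lipschitz maps $u=(v,w):Q_{\bar rL}\to\R\times\R^6$, fields $G\in H^1(Q_{\bar rL};\M^{7\times3})$ with $|G|\le2K_0$, and functions $\mu\ge e(G)$, such that
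\begin{itemize}
\item[(a)] $\int\mu\le E_0L^{d-1}$;
\item[(b)] $u(L\,\cdot)/L\to u_0$ uniformly on $Q_{20}$;
\item[(c)] $\fint_{Q_r(Y)}|\nabla u-(G,0)|^{2d}\le(\tau r^{-\beta})^{2d}$ for every regular $Y$ and $1\le r\le10L$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that such a sequence exists for $\tau=D^{-2}$, where $D$ is large. The constants $c,C$ may depend on $\kappa,j_0,\zeta$, but not on $D$ or $L$. The constant $C_*$ depends on none of these. We write $e=e(G)$.

Let $G'=(g',H')$ be a measurable choice of a closest point to $G$ in $\mathcal C$, and put
\[
\er:=|\nabla u-(G,0)|+|G-G'| .
\]
Since $|G-G'|^2\le\min\{C,\tau^2e\}$, assumption (c) and Morrey's inequality give, for regular $Y$ and $1\le r\le10L$,
\begin{equation}\label{eq:err}
\fint_{Q_r(Y)}(\er+\er^3)\le C\tau r^{-\beta},\qquad\operatorname{osc}_{Q_r(Y)}u\le Cr .
\end{equation}

We need two phase indicators with values in $[0,1]$. Let $a$ be the Lipschitz function of $|g|$ which decreases linearly from $1$ to $0$ on $[0.3\kappa,0.4\kappa]$. Then
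\begin{equation}\label{eq:a}
|\nabla a|+|\nabla a|^2+\chi_{\{0<a<1\}}\le Ce .
\end{equation}
The cardinality of $\HH$ is uniformly bounded. Hence, between $0$ and the smallest norm in $\HH_0\setminus\{0\}$, there is an interval of length $1/C_*$ which has distance at least $1/C_*$ from the norms of all elements of $\HH$. Let $n$ be the function of $|H|$ which increases linearly from $0$ to $1$ on this interval. Then
\begin{equation}\label{eq:n}
|\nabla n|\le C_*\dist(H,\HH)|\nabla H|\le C_*e,\qquad|\nabla w|\le C(\er+e)\quad\text{on }\{n<1\}.
\end{equation}
To see the second bound, let $n<1$ and $H'\ne0$. If $H'\in\HH_0$, then $\er\ge c$. Otherwise $\dist(G',\KK)\ge c$, so that $\er+e\ge c$.

\step{I: Selection of sources.} We index the lines parallel to ${\rm e}_3$ by $\xi=(x',z)\in(-L/2,L/2)^{d-1}$. By the weak-type maximal inequality, on three quarters of them the maximal function of $\xi\mapsto\int\mu\,dx_3$ is at most $C_dE_0$. For small $E_0$, their points in $Q_{2L}$ are regular, and they even satisfy $\int_{Q_r(Y)}\mu\le C_dE_0r^{d-1}$.

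By (a) and the usual Modica--Mortola compactness argument, the fields $G(L\,\cdot)$ are precompact in $L^1$. By (b), and (c) with $r=10L$, they converge to $\nabla_xu_0$ on $Q_2$. Hence, for large $L$, half of all lines satisfy in addition
\begin{equation}\label{eq:line}
\int_{-2L}^0\big(|a-\chi_{\{x_3>-L\}}|+n\big)\,dx_3\le\frac L{100}.
\end{equation}
For $f\in\{a,n\}$, let $f_s(\xi,x_3)$ be the mean of $f(\cdot,x_3)$ on $\xi+(-s,s)^{d-1}$. Summing Poincar\'e's inequality over dyadic scales, we obtain on a.e.\ such line, for $s\le10L$,
\begin{equation}\label{eq:column}
\int|a-a_s|\,dx_3\le Cs,\qquad\int|n-n_s|\,dx_3\le C_*E_0\,s .
\end{equation}
By \eqref{eq:n} and \eqref{eq:line}, we have $n\le\frac1{100}+C_*E_0$ on the whole line. For small $E_0$, its regular points $Y$ thus satisfy
\begin{equation}\label{eq:nsmall}
\fint_{Q_r(Y)}n\le\frac18\qquad\text{for }r\le10L.
\end{equation}

On each of these lines choose the point $Y$ whose height $t_0\in[-2L,0]$ minimizes $t\mapsto\int_{-2L}^t(a-\frac12)\,dx_3$. By \eqref{eq:line}, $|t_0+L|\le L/25$. For $r\le L/2$, the mean of $a$ is at least $\frac12$ on $(t_0,t_0+r)$ and at most $\frac12$ on $(t_0-r,t_0)$. By \eqref{eq:a}, the set $\{0<a<1\}$ has length at most $C$ on the line. Hence, for $r\ge r_1:=C$, both $\{a=0\}$ and $\{a=1\}$ have length at least $r/4$ in $(t_0-r,t_0+r)$. Using \eqref{eq:column} with $s=cr$, and then Poincar\'e's inequality, we find $\int_{Q_r(Y)}|\nabla a|\ge cr^{d-1}$. By \eqref{eq:a} and the Cauchy--Schwarz inequality,
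\begin{equation}\label{eq:source}
\int_{Q_r(Y)}\mu\ge cr^{d-1}\quad\text{for }r_1\le r\le L/2,\qquad|\{0<a<1\}\cap Q_{r_1}(Y)|\ge c .
\end{equation}
Let $\mathcal S$ be a maximal family of these points for which the cubes $Q_{r_1}(Y)$ are disjoint. Then $\#\mathcal S\ge cL^{d-1}$. By (a) and \eqref{eq:source}, every $R$-separated subset of $\mathcal S$ has at most $C(L/R)^{d-1}$ elements, for $r_1\le R\le10L$.

\step{II: The elastic background.} The charge is not invariant under translations of $w$, so we subtract a slowly varying field. We use medians, as in \cite{DCL}. Let $f$ be a component of $w$. Let $Q\subset\tilde Q$ be cubes centered in $\mathcal S$, with half-sides $r\ge1$ and $\tilde r\le\min\{3r,10L\}$. Suppose that the medians of $f$ on these cubes are, in some order, $m_-<m_+$. Let $\tilde f$ be the truncation of $(f-m_-)/(m_+-m_-)$ to $[0,1]$. By \eqref{eq:nsmall}, the function $(1-n)\tilde f$ vanishes on a subset of $\tilde Q$ of measure $|Q|/2$, and is at least $\frac12$ on a subset of measure $|Q|/4$. Therefore
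\[
c_dr^{d-1}\le\int_{\tilde Q}|\nabla n|+\frac1{m_+-m_-}\int_{\tilde Q\cap\{n<1\}}|\nabla w| .
\]
The first integral is at most $C_*E_0r^{d-1}$. We fix $E_0$ so small that it can be absorbed; this is the last condition on $E_0$. By \eqref{eq:err} and \eqref{eq:n} we get $m_+-m_-\le C(1+\tau r^{1-\beta})$. Summing over dyadic scales, and using \eqref{eq:err} for $r=1$, we find for $Y,\bar Y\in\mathcal S$
\[
|f(Y)-f(\bar Y)|\le\varpi(|Y-\bar Y|_\infty),\qquad\varpi(t):=C\big(\log(D+t)+\tau(D+t)^{1-\beta}\big).
\]

Define $\bar w$ componentwise by $\bar f(X):=\min_{Y\in\mathcal S}\{f(Y)+\varpi(|X-Y|_\infty)\}$. With $\theta:=1-2\gamma$, set
\[
r(X):=D+\min_{Y\in\mathcal S}|X-Y|_\infty,\qquad\rho:=1+\big(r^\theta-(2D)^\theta\big)_+,\qquad U:=(w-\bar w,\rho).
\]
We work in $\mathcal R:=(-2L,2L)^3\times(-L,L)^m$, where $r\le4L$. Since $\varpi$ is concave, we have there, and on the doubled cubes of Step III,
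\begin{equation}\label{eq:U}
|\nabla\bar w|\le C(r^{-1}+\tau r^{-\beta}),\qquad|\nabla\rho|\le Cr^{\theta-1},\qquad1\le|U|\le Cr .
\end{equation}
Moreover, for $D\ge r_1$,
\begin{equation}\label{eq:Usource}
|U|\le C\log D\qquad\text{on }Q_{r_1}(Y),\ Y\in\mathcal S .
\end{equation}

\step{III: Local estimates.} For each dyadic $R\in[D/2,4L]$, Step I allows us to cover $\mathcal R\cap\{R\le r<2R\}$ by $C(L/R)^{d-1}$ cubes $Q$ of half-side $R/100$, centered in this set. On each doubled cube $2Q$ the function $r$ is comparable to $R$, and $2Q\subset Q_{2.1R}(Y)$ for some $Y\in\mathcal S$. Put $\bar\er:=\er+\er^3+\tau r^{-\beta}$. We claim that
\begin{equation}\label{eq:loc}
\int_{2Q}|U|^{\gamma-1}\bar\er\le CR^{d-1-\gamma},\qquad\int_Q|U|^{\gamma-1}|H'|^2\le CR^{d-1+\gamma}.
\end{equation}
If $R\le8D$, the first bound follows from \eqref{eq:err}, $|U|\ge1$, and $\tau=D^{-2}$. If $R>8D$, then $|U|\ge cR^\theta$, and it follows from \eqref{eq:err} and $\theta(1-\gamma)+\beta\ge1+\gamma$.

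For the second bound, let $\Pi$ be a bounded Lipschitz map on $\M^{6\times3}$ which, near each element of $\HH$, is identically equal to that element. Then $\hat H:=\Pi(H)$ satisfies $|\hat H-H'|\le C\er$ and $|\nabla\hat H|\le Ce$. The Hessian of $U\mapsto|U|^{1+\gamma}$ is at least $\gamma|U|^{\gamma-1}\Id$. Let $\Xi:=(1+\gamma)|U|^{\gamma-1}(w-\bar w)$ be its gradient in the first six variables. By \eqref{eq:U},
\[
\hat H:\nabla_x\Xi\ \ge\ |U|^{\gamma-1}\big(\gamma|H'|^2-Cr^{\theta-1}|H'|-C\bar\er\big)\ \ge\ |U|^{\gamma-1}\Big(\frac\gamma2|H'|^2-C\bar\er\Big).
\]
Here we used that $|H'|\le C|H'|^2$, since $\HH$ is finite, and that $D$ is large. We multiply by a cut-off function between $Q$ and $2Q$ and integrate by parts. As $|\Xi|\le CR^\gamma$ and $\int_{2Q}e\le CR^{d-1}$, the left-hand side gives at most $CR^{d-1+\gamma}$. This proves \eqref{eq:loc}.

\step{IV: Balance of charge.} Let $\psi$ be a smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,\kappa/2]$ and to $0$ on $[3\kappa/4,\infty)$. By (b), the function $\psi(v/L)$ vanishes near $|x|_\infty=2L$, and it equals $1$ on the cubes $Q_{r_1}(Y)$, $Y\in\mathcal S$. This is where the enclosure of the phase is used. We pull back $\omega$ on each slice $\{z={\rm const}\}$ and identify $3$-forms with functions. Stokes' theorem gives
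\begin{equation}\label{eq:stokes}
\int_{\mathcal R}\psi(v/L)\,U^*d\omega=-\frac1L\int_{\mathcal R}\psi'(v/L)\,dv\wedge U^*\omega .
\end{equation}

The coefficients of $d\omega$ are bounded by $C|U|^{\gamma-1}$, and each of its terms contains at least two differentials of $p$ or $q$. On $\{0<a<1\}$ we have either $H'\in\HH_+$ or $\er\ge\kappa/20$. Comparing $\nabla_xU$ with $(H',0)$, we deduce from Lemma \ref{lem:charge} and \eqref{eq:U} that
\[
U^*d\omega\ge|U|^{\gamma-1}\Big(c\,\chi_{\{0<a<1\}}-C\big(r^{\theta-1}|H'|^2+r^{-2}+\bar\er\big)\Big).
\]
By \eqref{eq:loc} and $\theta=1-2\gamma$, the negative terms contribute at most $CR^{d-1-\gamma}$ on each cube $Q$.

On $\KK$ we have $|g||H|=0$, and therefore $|g'||H'|\le C(\sqrt e+\er)$. Consequently
\[
\frac1L\int_Q|dv\wedge U^*\omega|\le\frac{CR^\gamma}L\int_Q\big(\sqrt e+r^{-2}+\bar\er\big)\le CR^{d-1+\gamma-\beta}\le CR^{d-1-\gamma}.
\]
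We insert these estimates in \eqref{eq:stokes} and sum over all cubes. Using \eqref{eq:source}, \eqref{eq:Usource}, and $\#\mathcal S\ge cL^{d-1}$, we arrive at
\[
c\,(\log D)^{\gamma-1}L^{d-1}\le C\sum_R\Big(\frac LR\Big)^{d-1}R^{d-1-\gamma}\le CD^{-\gamma}L^{d-1}.
\]
This is false for large $D$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\Omega=Q_{\bar r}$. Let $\epsilon_1>0$ be a small number, fixed in Step III in terms of $M$, $d$, and $E_0$. We choose $\kappa$, $j_0$, and then $\zeta$ so that the bound in Lemma \ref{lem:upper} is at most $\epsilon_1$. We then take $\tau$ and $\Theta$ from Proposition \ref{prop:lower}. The remaining parameters $\sigma$, $\alpha$, and $\lambda$ are chosen in this order in Step II.

\step{I: The density.} For $\alpha\le1/(2K_0)$ define $T:\R^7\to\R^m$ by $T(v,w)=\alpha(v,\Theta^{-1/2}w,0)$. Given $F\in\M^{d\times d}$, multiply the lower left block of $F^TF$ by a Lipschitz cut-off function of $|F|$, equal to $1$ on $[0,2\sqrt d]$ and to $0$ on $[3\sqrt d,\infty)$. Project the result onto the convex set $\{TG:|G|\le2K_0\}$, and call the projection $T\mathsf G(F)$. The map $T\mathsf G$ is frame-indifferent and $C_d$-Lipschitz, and $\mathsf G(S(TG))=G$ for $|G|\le2K_0$. We set
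\[
W(F):=\alpha^2V(\mathsf G(F))+\lambda\dist^2\big(F,SO(d)S(T\mathsf G(F))\big).
\]
This density satisfies H1.--H4., with the wells $SO(d)S(TG)$, $G\in\KK$.

For a map $u(x)$ with $|\nabla u|\le2K_0$, let $y_u(X):=X+(0,Tu(x))$. The integrand of $E_\lambda(y_u,\cdot)$ equals $\alpha^2e(\nabla u)$. For a general $y$, let $G=\mathsf G(\nabla y)$, and let $\mu_0$ be $\bar C\alpha^{-2}$ times the integrand of $E_\lambda(y,\cdot)$. For a suitable dimensional constant $\bar C$,
\begin{equation}\label{eq:mu}
\mu_0\ge e(G)+\lambda^2\big(\Theta^{-1}|\nabla_zG|^2+|\nabla\nabla_zy|^2\big)+\lambda\dist^2(\nabla y,SO(d)S(TG)).
\end{equation}

\step{II: Removal of the rotations.} We claim that, whenever $y(L\,\cdot)/L\to y_{u_0}$ in $L^1(B_{\bar r})$,
\begin{equation}\label{eq:claim}
\liminf_{L\to\infty}\,\sigma^{-m}L^{1-d}\int_{B_{\bar rL}}\mu_0\ge\frac{E_0}2 .
\end{equation}
Assume the contrary, and pass to a subsequence. Let $\bar y$ be given by \eqref{eq:trunc} with $t=4\sqrt d$, normalized to have the same mean as $y$. Then $\int|\nabla y-\nabla\bar y|^2\le C(\sigma)\lambda^{-1}\int\mu_0$. For large $\lambda$, the function $\mu:=\mu_0+\sqrt\lambda\,|\nabla y-\nabla\bar y|^2$ has integral at most $E_0\sigma^mL^{d-1}$.

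Let $Y\in B_{2L}$ satisfy $\int_{B_r(Y)}\mu\le\sigma^mr^{d-1}$ for all $r>0$. Such points exist by the maximal inequality, as in the previous proof. Fix $1\le r\le10L$. Write $\KK=\{G_1,\dots,G_N\}$, and let $4t_0$ be the minimal distance between its elements. By \eqref{eq:mu}, where $\dist(G,\KK)\ge t_0$ we have
\[
|\nabla G|\le C_1\mu,\qquad|\nabla_zG|\le C_1\mu/\lambda,
\]
with $C_1$ independent of $\sigma$, $\alpha$, and $\lambda$. Set $E_j=\{|G-G_j|<t\}$ for $j\ge2$, and let $E_1$ be the complement of their union. By the coarea formula there is $t\in(t_0,2t_0)$ such that, after rescaling $B_{100r}(Y)$ to $B_{100}$,
\[
\sum\nolimits_j|D\chi_j|(B_{100})\le M_0\sigma^m,\qquad\sum\nolimits_j|D_z\chi_j|(B_{100})\le M_0/\lambda .
\]
Here $M_0$ is independent of $\sigma$, $\alpha$, and $\lambda$. We take $\sigma,\delta_0,\eta$ from Theorem \ref{thm:rig} for this $M_0$, set $\alpha=\delta_0/(2K_0)$, and require $\lambda\ge M_0/\eta$. From now on, $C$ may depend on all parameters except $\lambda$.

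Since $|G-G_j|\le C\dist(G,\KK)$ on $E_j$, Theorem \ref{thm:rig} applies with $P_j=TG_j$ and $\delta\le C/r$. Let $\bar F_r$ be the mean of $\nabla_zy$ on $B_r(Y)$. Combining the theorem with Poincar\'e's inequality and \eqref{eq:mu}, we find
\[
\fint_{B_r(Y)}|\nabla_zy-\bar F_r|^2\le C\min\{r^{-b},r\lambda^{-2}\}\le C\lambda^{-c}r^{-b/2},\qquad c:=\frac b{1+b}\le\frac12 .
\]
By summation over dyadic scales, the same bound holds with $\bar F_r$ replaced by the mean $\bar F$ of $\nabla_zy$ on $B_L$, which does not depend on $Y$. By \eqref{eq:mu}, it also holds with $\bar F$ replaced by the last $m$ columns of some $R\in SO(d)$. As $\bar F\to(0,\Id)^T$, we can choose $R\to\Id$.

We replace $y$ and $\bar y$ by $R^Ty$ and $R^T\bar y$, which leaves $G$ and $\mu$ unchanged. If the last $m$ columns of a rotation are close to those of $\Id$, then so are its last $m$ rows. Hence
\[
\fint_{B_r(Y)}|\nabla\bar y^z-(TG,\Id)|^2\le C\lambda^{-c}r^{-b/2}.
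\]
Define $u$ by letting $Tu$ be the projection of $\bar y^z-z$ onto the range of $T$. Since $\nabla u$ and $G$ are bounded independently of $\lambda$, and $b/2=2d\beta$, we have
\[
\fint_{B_r(Y)}|\nabla u-(G,0)|^{2d}\le C\lambda^{-c}r^{-2d\beta}.
\]
We now fix $\lambda$ so large that $C\lambda^{-c}\le\tau^{2d}$, and such that $\lambda/\sigma$ is an integer. The substitution $z\mapsto\sigma z$ turns the boxes into cubes and decreases the $z$-derivatives. After it, $u$, $G$, and $\mu$ satisfy (a) and (c) of Proposition \ref{prop:lower}. They also satisfy (b), because the maps $u(L\,\cdot)/L$ are equi-Lipschitz and converge in $L^1$. This contradiction proves \eqref{eq:claim}.

\step{III: Conclusion.} We take the density $W(\,\cdot\,\Delta_\lambda^{-1})$, whose wells all have determinant $\lambda^m$, and the deformations $y_i:=y_{u_i}\circ\Delta_\lambda$, $i=0,\dots,18$. The box $\Delta_\lambda\Omega$ is tiled by $(\lambda/\sigma)^m$ translates of $B_{\bar r}$ in the $z$-directions. From \eqref{eq:change}, \eqref{eq:claim}, and Lemma \ref{lem:upper} we obtain
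\[
I'(y_0)\ge\frac{\alpha^2E_0}{2\bar C},\qquad I''(y_i)\le(2\bar r)^m\alpha^2\epsilon_1\quad\text{for }i=1,\dots,18 .
\]
The first inequality in \eqref{eq:main} follows by choosing $\epsilon_1<E_0/(36M\bar C(2\bar r)^m)$. Finally, mollifying $y_0$ at scale $\eps^2$ shows that $I''(y_0)<+\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3d}]
Take $m=7$ and the density $P\mapsto W(S(P))$, with $W$ from Step I above. It is comparable to $\dist^2(P,T\KK)$. The three-dimensional energy of a map $u$ equals $(2\bar r)^{-7}$ times the energy $I_\eps$ of the deformation $(x,z)\mapsto(x,\lambda z+u(x))$, so the lower bound carries over. All recovery sequences used above are of this form, and the upper bounds carry over as well.
\end{proof}

\begin{remark}[Stability and cell formulas]
Replacing $W$ by a density between $W/2$ and $2W$ changes $I'$ and $I''$ by at most a factor $2$. Since $M$ is arbitrary, the phenomenon is stable under such perturbations. Our density is smooth near the wells, so it can be taken smooth everywhere. The bounds of \cite{P1,P2} then apply. By \eqref{eq:main}, for one of the $18$ interfaces the periodic cell energy exceeds $M$ times the optimal-profile energy, and the lower bound of \cite{P2} is not attained at $y_0$.
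\end{remark}

\end{document}
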